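\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{thm}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{rmq}[lm]{Remark}

\title{Dynamical determinants of negatively curved manifolds with cusps and an application to Smale's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

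\begin{document}

\begin{abstract}
We prove that the Ruelle zeta function of a manifold of variable negative curvature with hyperbolic cusps, or with regular asymptotically hyperbolic cusps, is meromorphic on $\C$. We also show that the zeta function and the resolvent of the flow may fail to continue when the curvature is only pinched. Both results come from splitting a transfer operator into a nuclear part, which has a Taylor expansion at the cusp, and a small part without trace.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a complete, connected, oriented $\mathcal{C}^\infty$ Riemannian manifold of dimension $n+1\geqslant2$ and negative sectional curvature, and let $\varphi_t$ be the geodesic flow on its unit tangent bundle $SM$. The Ruelle zeta function is
\begin{equation}\label{zeta}
\zeta(s)=\prod_\gamma\left(1-e^{-s\ell_\gamma}\right),\qquad \re s\gg1,
\end{equation}
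where $\gamma$ runs over the primitive closed orbits and $\ell_\gamma$ is the period. Smale \cite{Sma} asked whether such products continue meromorphically to $\C$. For compact $M$ this was proved by Giulietti, Liverani and Pollicott \cite{GLP} and by Dyatlov and Zworski \cite{DZ}, after work in the analytic category \cite{Rue,Fri}. The case of Axiom A flows is due to Dyatlov and Guillarmou \cite{DG}. In all these results the closed orbits stay in a compact set.

Here we suppose that $M$ is the union of a compact set and of finitely many disjoint \emph{cusps}
\begin{equation}\label{cusp}
\left]0,1\right]_x\times(\R^n/\Gamma)_\theta,\qquad g=a(x)^2\frac{dx^2}{x^2}+x^2h(x).
\end{equation}
The lattice $\Gamma$, the function $a>0$ and the family $h(x)$ of Euclidean metrics on $\R^n$ depend on the cusp. We call the cusp \emph{tame} if, as $x\to0$, the function $a$ tends to some $a_0>0$, the metric $h$ tends to the standard one, and $(x\partial_x)^ja$ and $(x\partial_x)^jh$ tend to $0$ for all $j\geqslant1$. The curvature then tends to $-a_0^{-2}$. A tame cusp is \emph{regular} if $a$ and $h$ are smooth up to $x=0$, and \emph{hyperbolic} if $a=1$ and $h$ is constant.

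When all of $M$ has constant curvature, $\zeta$ can be continued with the Selberg trace formula \cite{GW,GP} or, for surfaces, with transfer operators of analytic boundary maps \cite{May,Mor,FP}. Neither tool exists in variable curvature. For variable curvature and hyperbolic cusps, Guedes Bonthonneau and Weich \cite{GBW} continued to $\C$ the resolvent
\begin{equation}\label{resolvent}
\cR(s)(f_1,f_2)=\int_0^\infty\int_{SM}e^{-st}f_1\cdot(f_2\circ\varphi_t)\,d\mathrm{vol}\,dt,\qquad f_1,f_2\in\mathcal{C}_c^\infty(SM),\quad\re s>0.
\end{equation}
Their introduction raises three problems which, to our knowledge, have remained open. They suggest that Smale's conjecture could hold for these manifolds. They leave open the case of cusps whose curvature is only close to $-1$. And they conjecture that the continuation of the resolvent fails if the curvature in the cusps is merely pinched.

Our main result is Theorem \ref{main}: \emph{if the cusps are regular, then $\zeta$ and $\cR$ extend meromorphically to $\C$.} This proves Smale's conjecture for the manifolds of \cite{GBW} (see Remark \ref{fin} for non-orientable ones), and it allows the curvature to vary in the cusps as well. Theorem \ref{counter} then confirms their conjecture: \emph{there are surfaces with one tame cusp, with curvature as close to $-1$ as we wish and tending to $-1$ at infinity, for which neither $\zeta$ nor $\cR$ extends meromorphically to $\C$.}

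The key idea is taken from Jézéquel's work on expanding circle maps \cite{Jez}. There, following Baladi and Tsujii \cite{BT,Bal}, a transfer operator is cut in frequency into a nuclear part and a small part whose products have zero flat trace. The nuclear part is differentiable with respect to parameters, although the whole operator loses derivatives. We apply this to the return map of the flow to a section. A cusp creates infinitely many branches, whose sum diverges unless $\re s$ is large. Our parameter is the angular momentum $J$ of the excursion, and we expand the nuclear part at $J=0$, where the branch stops being a diffeomorphism. It turns out that a cusp is seen only through the integrals \eqref{moment}, which we call its moments.

Several other ingredients are borrowed. Summing parabolic branches after a Taylor expansion is Mayer's method for the Gauss map \cite{May}. We describe a branch by half of its initial and half of its final coordinates, as Rugh does \cite{Rugh}. Hyperbolicity is expressed by a quadratic form as in \cite{Lew}, and our spaces are weighted spaces of Fourier series as in \cite{FR}. The special role of the zeroth Fourier mode in a cusp already appears in \cite{GBW}. The cusp of Theorem \ref{counter} is of the kind used by Dal'Bo, Otal and Peigné \cite{DOP} to study Poincaré series.

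In \S\ref{s1}, we introduce the frequency blocks and the Hilbert spaces.

In \S\ref{s2}, we split a single branch. Lemma \ref{degenerate}, on degenerating branches, is the main estimate.

In \S\ref{s3}, we integrate the geodesic flow in a cusp and study the moments.

In \S\ref{s4}, we build the transfer operator and split it (Proposition \ref{fonda}).

In \S\ref{s5}, we relate its determinant to the closed geodesics.

In \S\ref{s6}, we state and prove the two theorems.

\section{A Paley--Littlewood decomposition adapted to quadratic forms}\label{s1}

Fix a finite set $I$, real quadratic forms $(Q_i)_{i\in I}$ on $\R^{2n}$, a constant $c>0$ and an integer $D\geqslant1$. For $\varepsilon>0$ and $k,l\in\Z^{2n}$ put
\[
\nu_i(k)=\varepsilon\left\lfloor\varepsilon^{-1}\arsinh Q_i(k)\right\rfloor,\qquad\Delta=\Delta_{ji}(k,l)=\nu_j(k)-\nu_i(l).
\]
Between $Q_i(l)$ and $Q_j(k)$, the derivative of $\arsinh$ is at least $(1+C|k|^2+C|l|^2)^{-1}$. Hence we can fix $\varepsilon$, depending only on $c$ and the $Q_i$, such that for $(k,l)\neq0$
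\begin{equation}\label{gain}
Q_j(k)-Q_i(l)\geqslant\tfrac c2\left(|k|^2+|l|^2\right)\quad\Longrightarrow\quad\Delta\geqslant\varepsilon.
\end{equation}
We also have
\begin{equation}\label{poly}
e^{|\Delta|}\leqslant C(1+|k|+|l|)^4.
\end{equation}

For $r>0$, let $\B^r$ be the Hilbert space of families $(f_i)_{i\in I}$ of $\C^D$-valued distributions on $(\R/2\pi\Z)^{2n}$ such that
\[
\|f\|^2=\sum_{i,k}e^{-2r\nu_i(k)}|\widehat{f_i}(k)|^2<\infty.
\]
Smooth functions are dense in $\B^r$, and $\B^r$ embeds continuously in distributions. An operator $\M$ from the summand $i$ to the summand $j$ has a Fourier matrix $\M(k,l)$, and we set
\[
\|\M\|_1=\sum_{k,l}e^{-r\Delta}|\M(k,l)|.
\]
Up to a constant, this bounds the nuclear norm of $\M$ on $\B^r$. We say that an operator is \emph{triangular} if its entries vanish whenever $\Delta\leqslant0$. A product of bounded triangular operators is triangular, so its diagonal is zero. For $\lambda>0$, we write $\M^{\geqslant\lambda}$ for the triangular matrix obtained by keeping only the entries with $\Delta\geqslant\lambda$.

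\begin{lm}\label{tri}
If $\M$ is bounded on $L^2$, then $\|\M^{\geqslant\lambda}\|_{\B^r\to\B^r}\leqslant e^{-r\lambda}(1-e^{-r\varepsilon})^{-1}\|\M\|_{L^2\to L^2}$.
\end{lm}

\begin{proof}
Let $P^i_m$ be the projector on the frequencies where $\nu_i=m\varepsilon$. By orthogonality, $\sum_mP^j_{m+q}\M P^i_m$ has norm at most $\|\M\|_{L^2\to L^2}$ on $L^2$. Its norm on $\B^r$ is $e^{-rq\varepsilon}$ times its norm on $L^2$. Sum over the integers $q\geqslant\lambda/\varepsilon$.
\end{proof}

\section{Local decomposition of the transfer operator}\label{s2}

Fix open sets $V_i\subset\R^{2n}$ of diameter less than $1$, which we also view as subsets of the torus. A \emph{branch} from $i$ to $j$ consists of an open set $U\subset V_i$, a smooth volume preserving embedding $F:U\to V_j$ such that
\begin{equation}\label{hyp}
Q_j(k)-Q_i(l)\geqslant c\left(|k|^2+|l|^2\right)\quad\text{for all }y\in U,\ k\in\R^{2n},\ l={}^tDF(y)k,
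\end{equation}
and a function $G\in\mathcal{C}_c^\infty(U,\mathrm{End}\,\C^D)$. Its operator is defined by $(\M f)(F(y))=G(y)f(y)$, with $\M f=0$ outside $F(U)$. This operator is continuous on smooth functions and on distributions, its norm on $L^2$ is at most $\|G\|_\infty$, and
\begin{equation}\label{matrix}
\M(k,l)=(2\pi)^{-2n}\int e^{\mathrm{i}(l\cdot y-k\cdot F(y))}G(y)\,dy.
\end{equation}

\begin{lm}\label{regular}
The operator of a branch can be written $\M=\M_b+\M_c$, where $\M_b=\M^{\geqslant\varepsilon}$ and, for every $r>0$:
\begin{enumerate}[label=\roman*.]
\item $\|\M_b\|_{\B^r\to\B^r}\leqslant(e^{r\varepsilon}-1)^{-1}\|G\|_\infty$;
\item $\|\M_c\|_1\leqslant C\|G\|_{\mathcal{C}^N}$, where $C$ and $N$ depend on $r$, $F$ and a compact set containing $\supp G$.
\end{enumerate}
\end{lm}

\begin{proof}
The first point is Lemma \ref{tri}. By \eqref{gain}, the entries of $\M_c$ lie in the closed cone where $Q_j(k)-Q_i(l)\leqslant\frac c2(|k|^2+|l|^2)$. By \eqref{hyp} and compactness, $|l-{}^tDF(y)k|\geqslant C^{-1}(|k|+|l|)$ on this cone for $y\in\supp G$. Integrating by parts in \eqref{matrix}, these entries are $O((1+|k|+|l|)^{-N}\|G\|_{\mathcal{C}^N})$ for every $N$. We conclude with \eqref{poly}.
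\end{proof}

We turn to the branches that go far into a cusp. Write $k=(k_1,k_2)\in\R^n\times\R^n$ and assume that
\begin{equation}\label{signs}
\text{on }\{0\}\times\R^n\text{, the form }Q_j\text{ is positive definite and the form }Q_i\text{ is negative definite.}
\end{equation}
Fix $c_1,c_2\in\mathcal{C}_c^\infty(\R^{2n})$. For $z=(\theta,\theta')\in\R^{2n}$ and $\eta\in\R^n$ set
\[
E_{k,l}(z,\eta)=(2\pi)^{-2n}\,c_1(\theta,\eta)e^{\mathrm{i}(l_1\cdot\theta+l_2\cdot\eta)}\;c_2(\theta',\eta)e^{-\mathrm{i}(k_1\cdot\theta'+k_2\cdot\eta)}.
\]
Let $Z$ be a closed ball whose interior contains the projection of $\supp E_{k,l}$ on the variable $z$. Fix constants $(C_N)_{N\geqslant0}$, and say that $J:Z\to\R^n$ has \emph{size} $t$ if $\|J\|_{\mathcal{C}^N}\leqslant C_Nt$ for all $N$. For $w\in\mathcal{C}^\infty(Z,\mathrm{End}\,\C^D)$ and a multi-index $\alpha$, define the matrices
\[
\M[J,w](k,l)=\int_ZE_{k,l}(z,J(z))w(z)\,dz,\qquad\cN_\alpha[w](k,l)=\frac1{\alpha!}\int_Z\partial_\eta^\alpha E_{k,l}(z,0)w(z)\,dz.
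\]

\begin{lm}\label{degenerate}
There is $t_0\in\left]0,1\right[$ such that, for all integers $K\geqslant1$ and all $r>2K+8n$, the following holds for some $C$ and $N$:
\begin{enumerate}[label=\roman*.]
\item for $|\alpha|<K$ we have $\|\cN_\alpha[w]\|_1\leqslant C\|w\|_{\mathcal{C}^N}$, and $\cN_\alpha[w]$ has finite rank if $w$ is constant;
\item if $J$ has size $t\leqslant t_0$, and if we set $\M=\M[J,w]$ and $\M_b=\M^{\geqslant\frac12\log(1/t)}$, then
\[
\M=\M_b+\sum_{|\alpha|<K}\cN_\alpha[J^\alpha w]+\M_c\qquad\text{with}\qquad\|\M_c\|_1\leqslant Ct^K\|w\|_{\mathcal{C}^N}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
Write $R=|k|+|l|$ and $R_1=|k_1|+|l_1|$. We first show that there is $\delta_0\in\left]0,1\right[$ such that
\begin{equation}\label{biggain}
R^{-1}\leqslant\delta\leqslant\delta_0\ \text{ and }\ R_1\leqslant\delta R\quad\Longrightarrow\quad\Delta\geqslant\log(1/\delta).
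\end{equation}
By \eqref{signs}, we have $Q_j(k)\geqslant C^{-1}|k|^2-CR_1^2$ and $-Q_i(l)\geqslant C^{-1}|l|^2-CR_1^2$. If $\delta_0$ is small, one of the numbers $Q_j(k)$ and $-Q_i(l)$ is therefore at least $R^2/(8C)$, and the other is at least $-C\delta^2R^2$. Since $\arsinh$ is odd and $\delta R\geqslant1$, we get $\Delta\geqslant\log R^2-\log(\delta^2R^2)-C'$. This gives \eqref{biggain} after decreasing $\delta_0$.

We claim next that, for $|\alpha|\leqslant K$ and $\sigma\in[0,1]$,
\begin{equation}\label{entry}
e^{-r\Delta}\left|\int_Z\partial_\eta^\alpha E_{k,l}(z,\sigma J(z))w(z)\,dz\right|\leqslant C(1+R)^{|\alpha|-r/2}\|w\|_{\mathcal{C}^N},
\end{equation}
unless both $R>1/t$ and $\Delta\geqslant\frac12\log(1/t)$. We may assume that $R\geqslant\delta_0^{-2}$ and $t_0\leqslant\delta_0^2$. Put $\delta=\max(R^{-1/2},t^{1/2})$.

Suppose that $R_1>\delta R$. The phase of the integral is $l_1\cdot\theta-k_1\cdot\theta'+\sigma(l_2-k_2)\cdot J(z)$, and all the derivatives of its last term are $O(tR)=O(t^{1/2}R_1)$. If $t_0$ is small in terms of $C_1$, the gradient of the phase has norm at least $R_1/2$, and all its derivatives are $O(R_1)$. After $N$ integrations by parts, the integral is $O(R^{|\alpha|}R_1^{-N}\|w\|_{\mathcal{C}^N})$. As $R_1\geqslant R^{1/2}$, the bound \eqref{entry} follows from \eqref{poly} when $N\geqslant9r$.

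Suppose that $R_1\leqslant\delta R$, so that \eqref{biggain} applies. If $R>1/t$, then $\delta=t^{1/2}$ and we are in the excluded case. Otherwise $\delta=R^{-1/2}$, hence $e^{-r\Delta}\leqslant R^{-r/2}$, and the trivial bound on the integral gives \eqref{entry}. The claim is proved, and $t_0$ depends neither on $K$ nor on $r$.

The function $J=0$ has every size, so \eqref{entry} holds for all $(k,l)$ when $\sigma=0$. Since $r/2-K>4n$, summing over $\Z^{4n}$ gives the bound in the first point. If $w$ is constant, the Leibniz rule writes $\cN_\alpha[w](k,l)$ as a finite sum of products of a function of $k$ and a function of $l$. Thus the rank is finite.

For the second point, assume that $\|w\|_{\mathcal{C}^N}=1$, so that $\|J^\alpha w\|_{\mathcal{C}^N}\leqslant Ct^{|\alpha|}$. Consider first the entries with $R\leqslant1/t$. By Taylor's formula, the entry of $\M-\sum_{|\alpha|<K}\cN_\alpha[J^\alpha w]$ is
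\[
\sum_{|\alpha|=K}\frac K{\alpha!}\int_0^1(1-\sigma)^{K-1}\int_Z\partial_\eta^\alpha E_{k,l}(z,\sigma J(z))J(z)^\alpha w(z)\,dz\,d\sigma.
\]
After multiplication by $e^{-r\Delta}$, this is $O(t^K(1+R)^{K-r/2})$ by \eqref{entry}. The matrix $\M_b$ has $O(t^{-4n})$ entries in this range, each of weighted size $O(t^{r/2})$, so together they contribute $O(t^K)$.

When $R>1/t$, the bound \eqref{entry} applies separately to the entries of $\M-\M_b$ and to those of each $\cN_\alpha[J^\alpha w]$. Since $t^{|\alpha|}R^{|\alpha|}\leqslant t^KR^K$, all these weighted entries are $O(t^KR^{K-r/2})$. It remains to sum over $(k,l)$.
\end{proof}

\section{Geodesics in a cusp}\label{s3}

From now on all the cusps are tame. In the cusp \eqref{cusp}, let $H(x,J)=h(x)^{-1}J\cdot J$. Along a unit speed geodesic the angular momentum $J=x^2h(x)\dot\theta$ is constant, and
\[
(a\dot x/x)^2+x^{-2}H(x,J)=1.
\]
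Write $J=\rho\omega$ with $|\omega|=1$, and put $X=xH(x,\omega)^{-1/2}$. Choose $x_0<1$ so small that $\partial_x(x^2h)$ is positive definite for $x\leqslant x_0$. Then $\partial_xX>0$ there, and $(a\dot x/x)^2=1-\rho^2/X^2$. A geodesic that enters $\{x\leqslant x_0\}$ with $J\neq0$ turns back at $X=\rho$ and then leaves. It does so after a time $\tau(J)$ and a displacement $\Theta(J)\in\R^n$ given by
\begin{equation}\label{tauTheta}
\tau(J)=2\int_\rho^{X(x_0,\omega)}\frac{A(X,\omega)\,dX}{\sqrt{X^2-\rho^2}},\qquad\Theta(J)=2\int_\rho^{X(x_0,\omega)}\frac{\rho\,(AV)(X,\omega)\,dX}{X^2\sqrt{X^2-\rho^2}},
\end{equation}
where $A=a\,\partial\log x/\partial\log X$ and $V=h(x)^{-1}\omega/H(x,\omega)$. The geodesics with $J=0$ are vertical. In particular, no complete geodesic stays in $\{x\leqslant x_0\}$.

\begin{lm}\label{symbol}
As $\rho\to0$, the following holds:
\begin{enumerate}[label=\roman*.]
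\item $\tau=(2a_0+o(1))\log(1/\rho)$, and $\partial^\alpha_J\tau=O(\rho^{-|\alpha|}\log(1/\rho))$ for all $\alpha$;
\item $\partial_J^\alpha(\Theta-2a_0J/|J|^2)=o(\rho^{-1-|\alpha|})$ for all $\alpha$;
\item $\Theta$ is a diffeomorphism from a punctured neighbourhood of $0$ onto a neighbourhood of infinity, and its inverse $\cJ$ satisfies $\partial^\alpha\cJ(b)=O(|b|^{-1-|\alpha|})$;
\item if the cusp is regular, then $\tau$ and $\rho\Theta$ have asymptotic expansions $\sum_{j\geqslant0}\rho^j(e_j(\omega)+e'_j(\omega)\log\rho)$ with smooth coefficients, which may be differentiated term by term.
\end{enumerate}
\end{lm}

\begin{proof}
By tameness, $A-a_0$ and $V-\omega$ tend to $0$ as $X\to0$, together with all their derivatives with respect to $\log X$ and $\omega$. Insert in \eqref{tauTheta} a cutoff in $X$ with small support, equal to $1$ near $0$. This changes $\tau$ and $\Theta$ by functions of $(\rho,\omega)$ that are smooth up to $\rho=0$. With $X=\rho\cosh y$, what remains of $\tau$ and of $\rho\Theta$ has the form
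\[
I_m(\rho,\omega)=2\int_0^\infty W(\rho\cosh y,\omega)(\cosh y)^{-m}\,dy.
\]
Here $m=0$ for $\tau$ and $m=2$ for $\rho\Theta$, and $W$ is the cutoff times $A$ or $AV$ respectively. The operator $\rho\partial_\rho$ acts as $X\partial_X$ on $W$. The first point follows because the integrand is supported in an interval of length $\log(1/\rho)+O(1)$. The second follows by dominated convergence.

By the second point, $2a_0\Theta/|\Theta|^2$ extends to a $\mathcal{C}^1$ map tangent to the identity at $0$. The inverse function theorem and the chain rule give the third point.

If the cusp is regular, then $W$ is smooth up to $X=0$. For $\re z>0$ we have
\[
\int_0^\infty I_m\,\rho^{z-1}d\rho=\frac{\sqrt\pi\,\Gamma(\frac{z+m}2)}{\Gamma(\frac{z+m+1}2)}\int_0^\infty W(X,\omega)X^{z-1}dX.
\]
The right-hand side is meromorphic on $\C$, with poles of order at most two at the non-positive integers. It decays rapidly in vertical strips, as do its derivatives in $\omega$. Shifting the contour in the Mellin inversion formula proves the last point.
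\end{proof}

The passage through the cusp is the map $(\theta,J)\mapsto(\theta+\Theta(J),J)$. Fix $p\in\{0,\dots,2n\}$ and let $\Phi(J)$ be the $p$-th exterior power of its differential. Up to sign, the entries of $\Phi$ are $0$, $1$ or minors of $D\Theta$. Let $\psi:\R^n\to[0,1]$ be smooth, equal to $1$ near $0$, and with small support. The \emph{moments} of the cusp are the matrices
\begin{equation}\label{moment}
\mu_\alpha(s)=\frac1{\mathrm{vol}(\R^n/\Gamma)}\int_{\R^n}J^\alpha e^{-s\tau(J)}\Phi(J)\psi(J)\,dJ,\qquad\re s\gg1.
\end{equation}
We also set $w_s=\left((e^{-s\tau}\Phi\psi)\circ\cJ\right)|\det D\cJ|$, extended by zero to a smooth function on $\R^n$. By Lemma \ref{symbol}, we have $\Phi=O(\rho^{-2n})$ and, locally uniformly in $s\in\C$,
\begin{equation}\label{west}
|\partial^\beta(\cJ^\alpha w_s)(b)|\leqslant C_{\alpha\beta}|b|^{1-2a_0\re s-|\beta|}.
\end{equation}
The extra power of $|b|$ absorbs the logarithms and the $o(1)$.

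\begin{lm}\label{poisson}
For every $\alpha$:
\begin{enumerate}[label=\roman*.]
\item the function $s\mapsto\sum_{m\in\Gamma}(\cJ^\alpha w_s)(\cdot+m)-\mu_\alpha(s)$ extends to an entire function with values in $\mathcal{C}^\infty(\R^n/\Gamma)$;
\item if the cusp is regular, then $\mu_\alpha$ extends meromorphically to $\C$, with poles in $(2a_0)^{-1}\Z$.
\end{enumerate}
\end{lm}

\begin{proof}
For $\re s$ large, the change of variables $b=\Theta(J)$ shows that $\mu_\alpha(s)$ is the mean value of the periodic sum. The Fourier coefficient of this sum at a frequency $\xi\neq0$ is a constant times
\[
|\xi|^{-2N}\int e^{-\mathrm{i}\xi\cdot b}\Big(-\sum_j\partial_{b_j}^2\Big)^N(\cJ^\alpha w_s)(b)\,db,
\]
for any $N$. By \eqref{west}, these coefficients are entire in $s$ and decay rapidly in $\xi$, locally uniformly in $s$. This is the first point.

If the cusp is regular, the first point of Lemma \ref{symbol} forces $e_0'=-2a_0$ in the expansion of $\tau$. Hence, up to an error $O(\rho^{2a_0\re s+N})$ with $N$ arbitrary, the integrand of \eqref{moment} is a finite sum of terms $\rho^{2a_0s+j}(\log\rho)^{j'}e(s,\omega)$, with $j\in\Z$ and $e$ entire in $s$. Integrating in polar coordinates gives the second point.
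\end{proof}

\section{Decomposition of the transfer operator}\label{s4}

Fix a small $J_0>0$. For each cusp, let $S^-$ (resp. $S^+$) be the set of unit vectors based on $\{x=x_0\}$ with $|J|<2J_0$ and $\dot x<0$ (resp. $\dot x>0$). These hypersurfaces are transverse to the flow. A \emph{deep excursion} is a maximal piece of orbit in $\{x\leqslant x_0\}$ with $|J|\leqslant J_0$. Let $O\subset SM$ be the open set of vectors based outside all the regions $\{x\leqslant x_0\}$. Every orbit meets $O$.

\begin{lm}\label{section}
There are a hypersurface $\Sigma$ transverse to the flow, a function $\chi\in\mathcal{C}_c^\infty(\Sigma,[0,1])$ and $T_0>0$ such that:
\begin{enumerate}[label=\roman*.]
\item $\Sigma$ is the disjoint union of the $S^\pm$ and of finitely many discs contained in $O$;
\item an orbit segment whose interior does not meet $\{\chi=1\}$ has length at most $T_0$ or is contained in a deep excursion.
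\end{enumerate}
\end{lm}

\begin{proof}
The complement $\Omega$ of the deep excursions is relatively compact, because $x^2\geqslant H(x,J)$. Hence there are finitely many closed transverse discs in $O$ such that the orbit of each point of $\Omega$ meets one of them within a bounded time, in the past or in the future.

We make these discs disjoint by the usual argument (compare \cite{BW}). Suppose that the first few are disjoint, and take a thin flow box in $O$ around the next one. Each flow line of the box meets the earlier discs finitely many times, so it passes through the centre of a small disc, at constant time in the box, which avoids them. Finitely many such discs meet all the flow lines through the given disc. Small shifts in time make them disjoint, and we use them instead of the given disc.

Finally, enlarge all the discs slightly to open ones. Take $\chi=1$ on the closed discs and on $S^\pm\cap\{|J|\leqslant J_0\}$. If the interior of a segment as in the statement meets a deep excursion, then the segment is contained in it, since $\chi=1$ at the endpoints of the excursion. Otherwise the midpoint of the segment lies in $\Omega$, and this bounds its length.
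\end{proof}

For $y\in SM$ and $\tau>0$, let $\varpi(y,\tau)$ be the product of the numbers $1-\chi(\varphi_ty)$ over the times $t\in\left]0,\tau\right[$ such that $\varphi_ty\in\Sigma$. A \emph{transition} is a pair $(y,\tau)$ with $y\in\Sigma$ and $\varphi_\tau y\in\Sigma$. By transversality, the transitions form a manifold on which $y$ is a local coordinate and $\varpi$ is smooth. The local Poincaré maps $F:y\mapsto\varphi_\tau y$ preserve the symplectic form of $\Sigma$.

We now choose charts in which \eqref{hyp} holds. Let $\Sigma_0$ be a compact neighbourhood of $\supp\chi$ in $\Sigma$, and cover it by finitely many relatively compact Darboux charts. On $S^\pm$ we use the coordinates $(\theta,J)$. A vector tangent to $\Sigma$ determines, modulo the flow direction, a normal Jacobi field $Y$, and we set $q=\langle Y,Y'\rangle$. Since the curvature is at most $-\kappa_0^2$ for some $\kappa_0>0$,
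\[
\tfrac d{dt}\langle Y,Y'\rangle\geqslant|Y'|^2+\kappa_0^2|Y|^2.
\]
The lengths of the transitions from $\Sigma_0$ to $\Sigma_0$ are bounded below by some $2\tau_0>0$. Integrating, and keeping only the first and the last $\tau_0$ units of time, we find $c>0$ such that
\[
q(DF\,\xi)-q(\xi)\geqslant2c\left(|\xi|^2+|DF\,\xi|^2\right)
\]
for all these transitions and all tangent vectors $\xi$.

Use the symplectic form to identify vectors and covectors. Under this identification ${}^tDF$ becomes $DF^{-1}$. Subdivide the charts to get a cover $(V_i)_{i\in I}$ of $\supp\chi$ by open subsets of $\Sigma_0$ of diameter less than $1$, on each of which $q$ varies by less than $c$ in norm. Let $Q_i$ be the value of $q$ at one point of $V_i$. Then \eqref{hyp} holds for every transition from $V_i$ to $V_j$.

Moreover, \eqref{signs} holds if $V_i\subset S^-$ and $V_j\subset S^+$. Indeed, the covectors in $\{0\}\times\R^n$ correspond to the Killing fields $e\cdot\partial_\theta$. The tangential part of such a field is constant along a geodesic, so $q=\frac12\frac d{dt}(x^2h(x)(e,e))$, which has the sign of $\dot x$.

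Choose non-negative $\chi_i,\tilde\chi_i\in\mathcal{C}_c^\infty(V_i)$ with $\sum_i\chi_i=\chi$ and $\tilde\chi_i\chi_i=\chi_i$. Let $\C^D=\wedge^p\C^{2n}$. The transfer operator is
\begin{equation}\label{transfer}
(\cL(s)f)_j(y')=\chi_j(y')\sum_{i\in I}\ \sum_{(y,\tau):\ \varphi_\tau y=y'}\varpi(y,\tau)e^{-s\tau}\tilde\chi_i(y)\,(\wedge^pDF)(y)f_i(y).
\end{equation}
We write it as a sum of branches. First take the part made of the deep excursions, multiplied by $\psi(J)$. For $V_i\subset S^-$ and $V_j\subset S^+$ in the same cusp, it is the sum over $m\in\Gamma$ of the branches
\[
F(\theta,J)=(\theta+\Theta(J)-m,J),\qquad G=(\chi_j\circ F)\,\tilde\chi_i\,e^{-s\tau}\Phi\psi.
\]
We call them \emph{cuspidal}. By Lemma \ref{section}, the rest of \eqref{transfer} involves only a compact set of transitions. A partition of unity cuts it into finitely many branches, which we call \emph{ordinary}.

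For a cuspidal branch, take $\theta'=\theta+\Theta(J)-m$ instead of $J$ as a variable in \eqref{matrix}. This identifies its operator with
\begin{equation}\label{cuspidal}
\M[J_m,w_{s,m}],\qquad J_m(z)=\cJ(m+\theta'-\theta),\quad w_{s,m}(z)=w_s(m+\theta'-\theta),
\end{equation}
where $c_1=\tilde\chi_i$ and $c_2=\chi_j$. By Lemma \ref{symbol}, the function $J_m$ has size $t=1/|m|$ for large $m$, with constants that do not depend on $\psi$. We now fix $\psi$ with support so small that only such $m$, with $|m|\geqslant1/t_0$, give non-zero branches.

For each cusp $\mathfrak c$ and each constant matrix $W$, let $\Pi_{\mathfrak c,\alpha}[W]$ be the sum of the operators $\cN_\alpha[W]$ over the pairs $V_i\subset S^-$, $V_j\subset S^+$ of that cusp. It has finite rank.

\begin{prop}\label{fonda}
There is $s_0>0$ with the following property. For every bounded open disc $\D\subset\C$, there are $r$, $K\geqslant1$ and families $\cL_b(s)$, $\cL_c(s)$ of operators on $\B^r$, defined for $s\in\D$, such that:
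\begin{enumerate}[label=\roman*.]
\item $\cL_b$ is holomorphic for the operator norm, and $\|\cL_b(s)\|\leqslant\frac12$;
\item $\cL_c$ is holomorphic for the nuclear norm;
\item if $s\in\D$ and $\re s>s_0$, then
\begin{equation}\label{decomp}
\cL(s)=\cL_b(s)+\cL_c(s)+\sum_{\mathfrak c}\sum_{|\alpha|<K}\Pi_{\mathfrak c,\alpha}[\mu_{\mathfrak c,\alpha}(s)];
\end{equation}
\item for the same $s$, we have $\cL_b=\sum\M_b$, where the sum is over the branches, each $\M_b$ is triangular, and $\sum(\|\M_b\|+\|\M-\M_b\|_1)<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{west} and Lemma \ref{symbol}, the $L^2$ operator norm of \eqref{cuspidal} and every $\mathcal{C}^N$ norm of $w_{s,m}$ are $O(|m|^{2n+1-2a_0\re s})$, uniformly on $\D$. The exponent does not depend on $N$. Choose $s_0$ such that, for every cusp, this exponent is less than $-n$ when $\re s>s_0$. Choose $K$ such that it is less than $K-n-1$ on $\D$, and let $r>2K+8n$.

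Apply Lemma \ref{regular} to the ordinary branches and Lemma \ref{degenerate} to the cuspidal ones, and set $\cL_b=\sum\M_b$. By Lemma \ref{tri}, on $\D$ we have
\[
\sum\|\M_b\|\leqslant\frac C{1-e^{-r\varepsilon}}\Big(e^{-r\varepsilon}+\sum_{\mathfrak c}\sum_{|m|\geqslant1/t_0}|m|^{K-r/2}\Big),
\]
where $C$ does not depend on $r$. We fix $r$ so large that this is at most $\frac12$. The series $\sum\M_c$ converges for the norm $\|\cdot\|_1$, uniformly on $\D$, since its cuspidal terms are $O(|m|^{-n-1})$. The terms of both series are holomorphic in $s$.

For $\re s>s_0$, the series $\sum_m\cN_\alpha[J_m^\alpha w_{s,m}]$ converges absolutely by the first point of Lemma \ref{degenerate}, which gives the last assertion. Its sum is $\cN_\alpha$ applied to the function $\sum_m(\cJ^\alpha w_s)(m+\theta'-\theta)$. By Lemma \ref{poisson}, this sum is $\cN_\alpha[\mu_\alpha(s)]$ plus an entire family of nuclear operators. We define $\cL_c$ as the sum of these entire families and of $\sum\M_c$.
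\end{proof}

\section{Flat trace of the transfer operator}\label{s5}

Let $P_\gamma$ be the linearized Poincaré map of $\gamma$. The dynamical determinants of the flow are
\begin{equation}\label{det}
d_p(s)=\exp\Big(-\sum_\gamma\sum_{j\geqslant1}\frac{e^{-sj\ell_\gamma}}j\,\frac{\tr\wedge^pP_\gamma^j}{|\det(I-P_\gamma^j)|}\Big),\qquad0\leqslant p\leqslant2n.
\end{equation}
The curvature is pinched and all closed geodesics meet a fixed compact set. Hence their lengths are bounded below, their number grows at most exponentially with the length, and the last quotient in \eqref{det} is bounded. We increase $s_0$ so that \eqref{zeta} and \eqref{det} converge absolutely for $\re s>s_0$.

The unstable space at $v$ projects isomorphically onto $v^\perp$, which is oriented. Thus $\det(I-P_\gamma^j)=\sum_p(-1)^p\tr\wedge^pP_\gamma^j$ has sign $(-1)^n$, and we get Ruelle's factorization
\begin{equation}\label{factor}
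\zeta=\prod_{p=0}^{2n}d_p^{(-1)^{n+p}}.
\end{equation}

We shall use the following fact. Let $\phi$ be a smooth map from an open subset of $\R^{2n}$ to the unit ball of $\R^{2n}$, whose zeros are non-degenerate, and let $f$ be smooth with compact support in that subset. As the heat kernel of the torus is an approximate identity,
\begin{equation}\label{heat}
\lim_{\delta\to0^+}\sum_{k\in\Z^{2n}}e^{-\delta|k|^2}(2\pi)^{-2n}\int e^{\mathrm{i}k\cdot\phi(y)}f(y)\,dy=\sum_{\phi(y)=0}\frac{f(y)}{|\det D\phi(y)|}.
\end{equation}

A \emph{chain} of length $m$ is a sequence of transitions $(y_1,\tau_1),\dots,(y_m,\tau_m)$, each of which starts where the previous one ends. Its \emph{weight} is $\prod_i\chi(y_i)\varpi(y_i,\tau_i)$. A closed chain runs along a closed orbit. We then write $\ell=\sum\tau_i$, and $P$ for the product of the differentials of its Poincaré maps.

\begin{lm}\label{trace}
For $s\in\D$ with $\re s>s_0$ and $m\geqslant1$, the operator $\cL^m-\cL_b^m$ is nuclear, and
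\[
\tr(\cL^m-\cL_b^m)=\sum_{\text{closed chains of length }m}(\text{weight})\times\frac{e^{-s\ell}\tr\wedge^pP}{|\det(I-P)|}.
\]
\end{lm}

\begin{proof}
By the last point of Proposition \ref{fonda}, the operator $\cL^m-\cL_b^m$ is the sum, absolutely convergent in nuclear norm, of the operators
\[
\M_m\cdots\M_1-(\M_m)_b\cdots(\M_1)_b
\]
over all sequences of $m$ branches. The trace of such an operator is the sum of its diagonal entries. The second product is triangular and does not contribute. The first product contributes only if it maps a summand to itself, and then it has the form \eqref{matrix}, with $F$ the composite map and $G$ the product of the amplitudes.

The fixed points of $F$ are non-degenerate: if ${}^tDF\,k=k$, adding the inequalities \eqref{hyp} gives $k=0$. By \eqref{heat} with $\phi(y)=y-F(y)$, the trace is $\sum_{F(y)=y}\tr G(y)/|\det(I-DF(y))|$. We sum over the branches, using $\sum_i\tilde\chi_i\chi_i=\chi$.
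\end{proof}

\begin{lm}\label{count}
Let $c_{m,j}$ be the total weight of the closed chains of length $m$ that run $j$ times around a given primitive closed orbit. Then $\sum_mc_{m,j}/m=1/j$.
\end{lm}

\begin{proof}
Order cyclically the points where the orbit meets $\supp\chi$. Let $\mathsf X$ be the diagonal matrix of the values of $\chi$ at these points. Let $\mathsf S$ be the matrix of the cyclic shift, with one of its entries equal to $1$ replaced by a small variable $\xi$. The matrix of the weighted transitions between these points is
\[
\mathsf A=\mathsf{XS}\sum_{i\geqslant0}((I-\mathsf X)\mathsf S)^i,
\]
so that $\tr\mathsf A^m=\sum_jc_{m,j}\xi^j$. By Lemma \ref{section}, one of the values of $\chi$ is $1$, so $(I-\mathsf X)\mathsf S$ is nilpotent. Since $I-\mathsf A=(I-\mathsf S)(I-(I-\mathsf X)\mathsf S)^{-1}$, we get $\det(I-\mathsf A)=1-\xi$. Take logarithms and compare the coefficients.
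\end{proof}

\begin{lm}\label{fredholm}
For $s\in\D$ with $\re s>s_0$, the spectral radius of $\cL(s)$ on $\B^r$ is less than $1$, and
\begin{equation}\label{kneading}
d_p(s)=\det\left(I-(I-\cL_b(s))^{-1}(\cL(s)-\cL_b(s))\right).
\end{equation}
\end{lm}

\begin{proof}
The Fredholm determinant $f(z)=\det((I-z\cL_b)^{-1}(I-z\cL))$ is holomorphic for $|z|<2$. Near $0$, its logarithmic derivative is $-\tr(\cL(I-z\cL)^{-1}-\cL_b(I-z\cL_b)^{-1})$, see \cite[\S IV.3]{GK}. Hence
\[
f(z)=\exp\Big(-\sum_{m\geqslant1}\frac{z^m}m\tr(\cL^m-\cL_b^m)\Big)
\]
for small $z$. The weights are non-negative, so Lemmas \ref{trace} and \ref{count} show that this series converges absolutely for $|z|\leqslant1$, and that $f(1)=d_p(s)$. In particular $f$ has no zero in the closed unit disc, and thus $I-z\cL$ is invertible there.
\end{proof}

To treat the resolvent, take $p=0$ and let $f_1,f_2$ be supported in $O'=O\setminus\supp\chi$. For $y\in V_i$ put
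\begin{align*}
f^-_{s,i}(y)&=\chi_i(y)\int_0^\infty e^{-st}\varpi(\varphi_{-t}y,t)f_1(\varphi_{-t}y)\,dt,\\
f^+_{s,i}(y)&=\tilde\chi_i(y)\int_0^\infty e^{-st}\varpi(y,t)f_2(\varphi_ty)\,dt.
\end{align*}
By Lemma \ref{section}, only the times $t\leqslant T_0$ contribute. So $f_s^\pm$ are entire in $s$, with values in smooth functions. We write $\langle\cdot,\cdot\rangle$ for the bilinear pairing, and normalize the Liouville measure to be $dt\,dy$ near $\Sigma$.

\begin{lm}\label{corr}
For $s\in\D$ with $\re s>s_0$, the function $\cR(s)(f_1,f_2)$ is the sum of an entire function and of $\langle f_s^+,(I-\cL(s))^{-1}f_s^-\rangle$.
\end{lm}

\begin{proof}
In \eqref{resolvent}, insert a factor $1=\chi+(1-\chi)$ for each crossing of $\supp\chi$ by the segment from $v$ to $\varphi_tv$, and expand. The term without any factor $\chi$ involves only $t\leqslant T_0$, so it is entire. In the terms with $m+1$ factors $\chi$, take as variables the first selected crossing, the time before it, and the time after the last selected crossing. These terms add up to $\langle f_s^+,\cL(s)^mf_s^-\rangle$. We sum over $m$ by Lemma \ref{fredholm}.
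\end{proof}

\section{Continuation of dynamical determinants}\label{s6}

\begin{thm}\label{main}
Let $M$ be a complete, connected, oriented $\mathcal{C}^\infty$ manifold of negative sectional curvature, which is the union of a compact set and of finitely many regular cusps. Let $\mathcal E$ be the union over the cusps of the sets $(2a_0)^{-1}\Z$. Then:
\begin{enumerate}[label=\roman*.]
\item each determinant $d_p$ extends meromorphically to $\C$, with poles contained in $\mathcal E$;
\item the Ruelle zeta function extends meromorphically to $\C$;
\item for all $f_1,f_2\in\mathcal{C}_c^\infty(SM)$, the function $\cR(s)(f_1,f_2)$ extends meromorphically to $\C$. Its poles belong to $\mathcal E$ or are zeros of $d_0$, and its polar parts are bilinear forms of finite rank in $(f_1,f_2)$.
\end{enumerate}
\end{thm}

\begin{proof}
It is enough to work on an arbitrary disc $\D$ that meets $\{\re s>s_0\}$. By Lemma \ref{poisson}, the moments are meromorphic with poles in $\mathcal E$. So \eqref{decomp} continues $\cL$ meromorphically to $\D$, with polar parts of finite rank.

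The Fredholm determinant is holomorphic on nuclear operators, and in the direction of an operator of finite rank it is a polynomial of degree at most that rank. By Proposition \ref{fonda}, the right-hand side of \eqref{kneading} is therefore a polynomial in the entries of finitely many moments, with coefficients holomorphic on $\D$. This proves the first point. The second follows from \eqref{factor}, since no $d_p$ vanishes identically.

For the last point take $p=0$. The family $(I-\cL_b)^{-1}(\cL-\cL_b)$ is compact and meromorphic on $\D$, with polar parts of finite rank, and $I-\cL(s)$ is invertible for $\re s>s_0$. By the meromorphic Fredholm theorem \cite[Appendix C]{DZb}, the family $(I-\cL)^{-1}$ is meromorphic on $\D$ with polar parts of finite rank. It is holomorphic near every point outside $\mathcal E$ where $d_0\neq0$. Lemma \ref{corr} now gives the result for functions supported in $O'$.

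Every orbit meets the open set $O'$. By a locally finite partition of unity, any test function is a finite sum of functions $f\circ\varphi_t$ with $f$ supported in $O'$, in a way that is linear in the test function. Composing $f_1$ or $f_2$ with $\varphi_t$ multiplies \eqref{resolvent} by $e^{\mp st}$ and adds an entire function. This gives the general case.
\end{proof}

Proposition \ref{fonda} holds for all tame cusps, so it can also carry a singularity of a moment over to $\zeta$ and $\cR$.

\begin{thm}\label{counter}
For every $\delta>0$ there is a complete oriented surface of finite area with one tame cusp, whose curvature lies in $[-1-\delta,-1+\delta]$ and tends to $-1$ at infinity, such that:
\begin{enumerate}[label=\roman*.]
\item $\zeta$ extends meromorphically to $\{\re s>\frac12\}$, but to no neighbourhood of $\frac12$;
\item for some $f_1,f_2\in\mathcal{C}_c^\infty(SM)$, the function $\cR(s)(f_1,f_2)$ extends meromorphically to $\{\re s>-\frac12\}$, but to no neighbourhood of $-\frac12$.
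\end{enumerate}
\end{thm}

\begin{proof}
Start from a hyperbolic once-punctured torus. In its cusp keep $h=1$ and take
\[
a(x)=1+\kappa\,\beta(x)/\log(1/x),
\]
where $0<\kappa<1$ and $\beta$ is a cutoff equal to $1$ near $0$ and supported in $[0,\frac12]$. This cusp is tame. Its curvature is $-a^{-2}(1-xa'/a)$, which has the required properties if $\kappa$ is small.

\emph{The singular moments.} Here $X=x$ and $A=a$. As $\int_\rho^\infty((x^2-\rho^2)^{-1/2}-x^{-1})\,dx=\log2$, formula \eqref{tauTheta} gives
\[
\tau=2\log(1/\rho)+2\kappa\log\log(1/\rho)+O(1).
\]
Also $\Theta'\sim-2\rho^{-2}$ by Lemma \ref{symbol}. Let $p\in\{0,1\}$ and $\sigma=p-\frac12$. For $p=0$, let $\mu=\mu_0$. For $p=1$ we have $\Phi=\left(\begin{smallmatrix}1&\Theta'\\0&1\end{smallmatrix}\right)$, and we let $\mu$ be the upper right entry of $\mu_0$. In both cases $\mu$ is holomorphic for $\re s>\sigma$, while all the other entries of all the moments are holomorphic for $\re s>\sigma-\frac12$. Setting $\rho=e^{-y}$, we find that, as the real number $s$ decreases to $\sigma$,
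\[
|\mu(s)|\asymp\int_1^\infty e^{-2(s-\sigma)y}y^{-2\kappa s}\,dy\asymp(s-\sigma)^{-1+2\kappa\sigma}.
\]
The exponent $-1\pm\kappa$ is not an integer, so $\mu$ has no meromorphic extension near $\sigma$.

\emph{Reduction to rank one.} Fix a real $s_1>s_0$, take for $\D$ an arbitrarily large disc containing $\sigma$ and $s_1$, and put $\lambda(s)=\mu(s)-\mu(s_1)$. Then \eqref{decomp} reads
\[
\cL(s)=\cL^0(s)+\lambda(s)\,u\otimes v.
\]
Here $\cL^0-\cL_b$ is a holomorphic nuclear family on $\D'=\D\cap\{\re s>\sigma-\frac12\}$, and $\cL^0(s_1)=\cL(s_1)$. The vector $u\in\B^r$ and the form $v\in(\B^r)'$ are read from the definition of $\cN_0$. For $p=0$, they are
\[
u_j=\chi_j(\theta,0)\delta_0(J)\quad(V_j\subset S^+),\qquad v(f)=\sum_{V_i\subset S^-}\int\tilde\chi_i(\theta,0)f_i(\theta,0)\,d\theta.
\]
For $p=1$, multiply $u_j$ by $\partial_\theta$ and replace $f_i$ by $dJ(f_i)$.

By the analytic Fredholm theorem, $T=(I-\cL^0)^{-1}$ is meromorphic on $\D'$, and $T(s_1)=\sum_m\cL(s_1)^m$. On $\D\cap\{\re s>\sigma\}$ we have
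\begin{equation}\label{rankone}
d_p=d^0\cdot(1-\lambda\,v(Tu)),\qquad(I-\cL)^{-1}=T+\frac\lambda{1-\lambda\,v(Tu)}\,(Tu)\otimes(v\circ T),
\end{equation}
where $d^0$ is holomorphic on $\D'$ and $d^0(s_1)=d_p(s_1)\neq0$. Since $d_2=d_0$, we have $\zeta=d_1/d_0^2$. With Lemma \ref{corr}, this gives the extensions to the two half-planes.

\emph{The resolvent.} Let $p=0$. Choose $f_1,f_2\geqslant0$ supported in $O'$, with $f_1>0$ just before some point of $S^-\cap\{J=0\}$ and $f_2>0$ just after some point of $S^+\cap\{J=0\}$. At $s=s_1$, the numbers $\langle f_s^+,\cL^mu\rangle$ and $v(\cL^mf_s^-)$ are non-negative, and they are positive for $m=0$. So the meromorphic functions $\langle f_s^+,Tu\rangle$ and $v(Tf_s^-)$ do not vanish identically on $\D'$. If $\cR(s)(f_1,f_2)$ were meromorphic near $\sigma$, then so would be $\tilde\lambda=\lambda/(1-\lambda\,v(Tu))$, by Lemma \ref{corr} and \eqref{rankone}. The same would hold for $\lambda=\tilde\lambda/(1+\tilde\lambda\,v(Tu))$, which is a contradiction.

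\emph{The zeta function.} Let $p=1$. The function $d_0$ is holomorphic near $\frac12$, so a meromorphic extension of $\zeta$ near this point would give one of $d_1$. By \eqref{rankone}, we reach a contradiction as soon as $v(Tu)\neq0$ at $s_1$.

Let $\M$ be a product of branches from $S^+$ to $S^-$, with composite map $F$. Suppose that $F(\theta',0)=(\theta,0)$, and put $e=dJ(DF\,\partial_\theta)$. We claim that $e$ is non-zero, with a sign that depends neither on $\M$ nor on the point. Use the orientation to identify normal Jacobi fields with functions. The field $Y$ defined by $\partial_\theta$ on $S^+\cap\{J=0\}$ satisfies $YY'>0$ initially, hence at all later times. So it keeps its initial sign, which does not depend on $\theta'$. The field $Y_0$ defined by $\partial_\theta$ on $S^-\cap\{J=0\}$ satisfies $Y_0Y_0'<0$, and its sign does not depend on $\theta$. As $(\theta,J)$ are Darboux coordinates, $e$ is, up to a fixed sign, the Wronskian
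\[
Y_0Y'-Y_0'Y=Y_0Y\left(Y'/Y-Y_0'/Y_0\right).
\]
The last factor is positive, which proves the claim.

Now expand $v(\M u)$ in Fourier series and apply \eqref{heat} to $\phi(\theta,\theta')=(\theta,0)-F(\theta',0)$, whose Jacobian at a zero has modulus $|e|$. Each zero contributes a non-negative product of cutoffs, times $e^{-s_1\sum\tau_i}$, times the sign of $e$. Summing over the branches, we obtain for $m\geqslant1$
\[
v(\cL(s_1)^mu)=\pm\sum(\text{weight})\times\exp\Big(-s_1\sum\tau_i\Big).
\]
The sum is over the chains of length $m$ from $S^+\cap\{J=0\}$ to $S^-\cap\{J=0\}$, and the sign does not depend on $m$. Also $v(u)=0$. Finally, some chain has positive weight. Indeed, the geodesic joining two distinct parabolic points of the universal cover projects to a geodesic with two vertical ends, and we may cut it at each point where $\chi>0$. Hence $v(Tu)\neq0$ at $s_1$.
\end{proof}

\begin{rmq}\label{fin}
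Theorem \ref{main} also holds if $M$ is not orientable. Only \eqref{factor} used the orientation, and it remains true if each term of \eqref{det} is multiplied by the orientation character of $\gamma^j$. To obtain these determinants, choose local orientations of $M$ over the $V_i$, using a single one for each cusp, and multiply each branch by the corresponding sign. The cuspidal branches are unchanged, and so are the proofs.

On the other hand, we used that the metric in each cusp is invariant under translations in $\theta$. Cusps without this symmetry are not covered.
\end{rmq}

\end{document}
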